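\documentclass[11pt]{article}
\usepackage[letterpaper,margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[shortlabels]{enumitem}
\usepackage{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\DeclareMathOperator{\E}{\mathbb{E}}
\DeclareMathOperator{\inhib}{inhib}
\newcommand{\IN}{\textsc{in}}
\newcommand{\OUT}{\textsc{out}}
\renewcommand{\paragraph}[1]{\medskip\noindent{\bf #1}:}

\title{Maximal Independent Set in Logarithmic Time\\ on an EREW PRAM}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We settle the randomized time complexity of the Maximal Independent Set (MIS) problem on the exclusive-read exclusive-write (EREW) PRAM: it is $\Theta(\log n)$. To our knowledge, this is the first improvement on the $O(\log^2 n)$ bound of Luby and of Alon, Babai, and Itai from 1986.

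Our algorithm computes the greedy MIS for a random order of the vertices. Fischer and Noever [SODA'18] showed that $O(\log n)$ parallel rounds suffice for this. Without concurrent memory access, however, one round costs $\Theta(\log n)$ steps. We dispense with rounds. The adjacency lists shrink and pass messages independently, each at a speed set by its current length.

We extend the dependency paths of Fischer and Noever so that they also record delays caused by long lists, and we show that the total delay along every such path is $O(\log n)$ with high probability. The algorithm uses $O(n+m)$ processors on a graph with $n$ vertices and $m$ edges. A variant finds an MIS in $O(\log n)$ time with $O(n+m)$ total work.
\end{abstract}

\section{Introduction and Related Work}

Maximal Independent Set (MIS) is the standard example of parallel symmetry breaking. Karp and Wigderson \cite{KW85} placed it in NC. Soon afterwards, Luby \cite{Lub86} and Alon, Babai, and Itai \cite{ABI86} gave randomized algorithms with $O(\log n)$ rounds, in each of which every vertex combines information from all its neighbors. If many processors may access one memory cell at the same time, a round can be done in constant time. On the EREW PRAM, where they may not, a round takes $\Theta(\log n)$ steps, and the running time is $O(\log^2 n)$. The lower bound in this model is $\Omega(\log n)$.

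Later papers removed the randomness and reduced the work; see, e.g., \cite{GS89,GJ26}. But we know of no $o(\log^2 n)$-time algorithm for general graphs on the EREW PRAM, or even on the CREW PRAM, which permits concurrent reads. For connected components, the same gap was closed by a long line of research, which led from $O(\log^2 n)$ \cite{HCS79} through $O(\log^{3/2}n)$ \cite{JM97} to $O(\log n)$ \cite{HZ96,CHL01}.

The closest work concerns the \emph{randomized greedy MIS}. It is obtained by scanning the vertices in random order and taking each vertex that has no neighbor taken before it. Blelloch, Fineman, and Shun \cite{BFS12} showed that w.h.p.\footnote{With high probability, that is, with probability at least $1-n^{-\gamma}$ for any prescribed constant $\gamma$. Hidden constants may depend on $\gamma$.} it can be evaluated in $O(\log^2 n)$ rounds. Fischer and Noever \cite{FN18} proved the tight bound of $O(\log n)$ rounds, which again gives $O(\log^2 n)$ EREW time. Mitrovi\'c and Sheu \cite{MS26} recently adapted their analysis to the query depth of the recursive version. Shen, Wan, Gu, and Sun \cite{SWGS22} evaluate the greedy MIS asynchronously in the binary-forking model with span $O(\log n\log\Delta)$, where $\Delta$ is the maximum degree. All these implementations may pay the logarithm of a degree at each step of a dependency path. We ask whether this cost can be avoided.

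\subsection{Our Results}

We show that it can.

\begin{theorem}\label{thm:main}
Given an $n$-vertex graph as an array of $m$ edges, an EREW PRAM with $O(n+m)$ processors can compute the greedy MIS for a uniformly random order in $O(\log n)$ time w.h.p.
\end{theorem}

For this input format, $\Omega(\log n)$ time is needed to find any MIS, even with concurrent reads and any number of processors. This follows from a theorem of Cook, Dwork, and Reischuk \cite{CDR86}; see Appendix~\ref{app:lower}. In Section~\ref{sec:cor} we obtain an MIS algorithm with $O(\log n)$ time and linear work. We also obtain $O(\log n)$-time EREW algorithms for maximal matching, $(\Delta+1)$-coloring, and correlation clustering. The deterministic case remains open.

\subsection{Overview of Our Method}

Give each vertex a random rank in $(0,1)$, and cut this interval into $O(\log n)$ \emph{layers} whose lengths double. A vertex that is still undecided at rank $t$ typically has $O(1/t)$ undecided neighbors. So only $O(1)$ of them lie in the current layer, and about $2^g$ lie $g$ layers further on. If the adjacency lists held only undecided vertices, a message that is needed $g$ layers later could be delivered in $O(g)$ steps. These costs would add up to $O(\log n)$.

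There are two obstacles. First, the degree bound that holds for all vertices is only $O(\log n/t)$ \cite{BFS12}, and using it would cost a factor $\log\log n$. Second, a list can discard a neighbor only after hearing from it. A late message therefore slows down lists that do not logically depend on it, and the slowdown spreads.

Fischer and Noever \cite{FN18} met an obstacle of the first kind, and we build on their solution. They do not bound all degrees. They count \emph{dependency paths}, in which each rejected vertex is preceded by the MIS vertex that eliminated it, and they reserve a separate stretch of the random order for each step of the path. A vertex of degree $d$ offers $d$ continuations but survives a stretch of length $s$ with probability at most $e^{-ds}$. The product is $O(1/s)$, whatever $d$ is. We add three ingredients.

\begin{enumerate}[(i)]
\item \emph{Self-compacting lists.} Each adjacency list is split by layers. Every part compacts itself again and again, in time logarithmic in its current length, and never waits for a global round to end.
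\item \emph{Chains.} We trace a late message back along a \emph{chain}. Within one layer, a chain is a dependency path. Between layers, it may also pass to a neighbor that merely kept a list long. We allow such a step only if the list was unusually long, and this pays for the step.
\item \emph{Counting sets.} We apply the trade-off between $d$ and $e^{-ds}$ to whole connected sets. This shows that $p$ steps of a dependency path within one layer cost a factor of about $1/p!$, which leaves room to account for the lengths of the lists along the path.
\end{enumerate}

Two further ideas have precedents. Running list maintenance at several time scales at once is familiar from connectivity algorithms \cite{JM97,CHL01}. That looking $g$ layers ahead involves only $2^{O(g)}$ neighbors underlies the sparsified MIS algorithms of \cite{GU19,Gha22}.

\subsection{Notation}

Logarithms are to base $2$. Memory cells hold $O(\log n)$ bits, and a processor can draw a random word in one step. We use two standard EREW routines. With $a$ processors, (segmented) prefix sums on $a$ items take $O(\log 2a)$ time, and so does sorting \cite{Col88}. For a set $S$ of vertices of the input graph, $N[S]$ consists of $S$ and all its neighbors. We call $S$ connected if it induces a connected subgraph. In Section~\ref{sec:upper}, $n$ may be any upper bound on the number of vertices.

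\section{Proof of Theorem~\ref{thm:main}: Upper Bound}\label{sec:upper}

\subsection{Framework}

\paragraph{Ranks and Layers}
The ranks $r(v)$ are independent and uniform in $(0,1)$. A vertex is \emph{earlier} than another if its rank is smaller. Let $I$ be the greedy MIS for this order. The \emph{status} of $v$ is \IN{} if $v\in I$, and \OUT{} otherwise. For $v\notin I$, the \emph{inhibitor} $\inhib(v)$ is the earliest neighbor of $v$ in $I$. Put
\[
\kappa(v)=r(v)\ \text{ for } v\in I,\qquad \kappa(v)=r(\inhib(v))\ \text{ for } v\notin I .
\]
We call $v$ \emph{alive at $t$} if $\kappa(v)>t$. The \emph{history up to $t$} consists of the vertices of rank at most $t$, together with their ranks. It determines which vertices are alive at $t$.

Let $J=\lceil(\gamma+2)\log n\rceil$ and $t_j=2^{j-J}$ for all integers $j\le J$. \emph{Layer $j$} is the interval $(t_{j-1},t_j]$. We write $\ell(v)$ for the layer of $r(v)$, and $k(v)$ for the layer of $\kappa(v)$. Thus $k(v)\le\ell(v)$, and $k(v)\ge k$ means that $v$ is alive at $t_{k-1}$. The \emph{level} of an edge $\{y,z\}$ is $\max\{\ell(y),\ell(z)\}$.

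The algorithm draws only the first $J$ bits of each rank. W.h.p.\ these strings are nonzero and distinct; otherwise it starts again. The strings then determine the order and the layers, and all layers $k(v)$ and $\ell(v)$ lie in $\{1,\dots,J\}$.

\paragraph{The Algorithm}
For a vertex $y$ and $j\ge\ell(y)$, the \emph{list} $\Lambda(y,j)$ has an entry for every neighbor $z$ such that $\{y,z\}$ has level $j$. It has one more entry, the \emph{head}, for $y$ itself. The \emph{base list} $\Lambda(y,\ell(y))$ is always created, and it contains all earlier neighbors of $y$. The other lists are created only if they contain a neighbor.

Each entry owns a \emph{mailbox}, which is a memory cell at a fixed address. The entry for $z$ in $\Lambda(y,j)$ and the entry for $y$ in $\Lambda(z,j)$ are \emph{twins}, and each stores the address of the other's mailbox. Each list is kept in an array with one processor per cell. There are $O(n+m)$ entries, and sorting and prefix sums set all this up in $O(\log n)$ time.

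From then on, say from time $0$, every list $\Lambda(y,j)$ repeats the following \emph{cycle}.
\begin{enumerate}[1.]
\item All entries read their mailboxes. Entries for neighbors that read \OUT{} are deleted.
\item The list tries to determine the status of $y$. A base list concludes \IN{} if no entry for an earlier neighbor remains, and \OUT{} if such an entry has read \IN. Any other list knows the status once its head has read it.
\item If the status is known, each remaining entry for a neighbor writes it into the mailbox of its twin, and the list \emph{stops}. Otherwise the remaining entries move to the front of the array, and the surplus processors retire.
\end{enumerate}
When the base list of $y$ stops, one processor outputs the status of $y$. It then visits the other lists of $y$ in order of increasing level and writes the status into the mailboxes of their heads.

Each mailbox has one reader and one writer. We read mailboxes only at even steps and write them only at odd steps, so all accesses are exclusive. Fix a constant $c$ such that a cycle that starts with $a$ entries takes at most $c\log(2a)$ steps, and a visit to a head takes at most $c$ steps.

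Let $D(y,j)$ be the time at which $\Lambda(y,j)$ stops. If $\{y,z\}$ has level $j$, then
\begin{equation}\label{eq:deliver}
\text{every cycle of $\Lambda(y,j)$ that starts at or after time $D(z,j)$ knows the status of $z$.}
\end{equation}
Indeed, $\Lambda(z,j)$ omits the message to $y$ only if it has received \OUT{} from $y$. In that case the last cycle of $\Lambda(y,j)$ started before $D(z,j)$. By induction on time, every status that is written is correct. By \eqref{eq:deliver} and induction on the rank of $y$, every list stops. So the algorithm outputs $I$, and it remains to bound $\max D(y,j)$.

\paragraph{The Delay of One List}
Define the \emph{trigger time} of $\Lambda(y,j)$ by
\[
\tau(y,j)=\begin{cases}
D(y,\ell(y))+c\,(j-\ell(y)) & \text{if } j>\ell(y),\\
D(\inhib(y),j) & \text{if } j=\ell(y),\ y\notin I,\\
\max\{D(z,j): z \text{ an earlier neighbor of } y\} & \text{if } j=\ell(y),\ y\in I,
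\end{cases}
\]
where $\max\emptyset=0$. A cycle that starts at or after $\tau(y,j)$ is the last cycle of its list. For an entry $z$ of $\Lambda(y,j)$, let $\delta(z)=D(z,j)$ if $z$ is a neighbor outside $I$, and let $\delta(z)=\infty$ otherwise. Let $\mathcal A(\theta)$ be the set of entries of the initial list with $\delta(z)\ge\theta$.

\begin{lemma}\label{lem:list}
There is a $\theta\in[0,\tau(y,j)]$ with $D(y,j)\le\theta+4c\log(2|\mathcal A(\theta)|)$.
\end{lemma}
\begin{proof}
Let $U$ be the maximum of the right-hand side over the integers $\theta\in[0,\tau(y,j)]$. Let cycle $i\ge0$ start at $\theta_i$ and take $d_i$ steps, and put $\sigma_i=U-\theta_i$. We claim that $d_i\le\sigma_i/2$ for every cycle. The choice $\theta=0$ gives $d_0\le\sigma_0/4$.

Suppose that the claim holds for cycle $i$ and that there is a cycle $i+1$. Then $\theta_i<\tau(y,j)$. By \eqref{eq:deliver}, all entries that survive cycle $i$ lie in $\mathcal A(\theta_i)$, so $d_{i+1}\le\sigma_i/4$. Since $\sigma_{i+1}=\sigma_i-d_i\ge\sigma_i/2$, the claim holds for cycle $i+1$. In particular, the last cycle ends by time $U$.
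\end{proof}

\paragraph{Chains}
The following notion extends the dependency paths of \cite{FN18}.

\begin{definition}\label{def:chain}
A \emph{chain} of length $L\ge0$ is a sequence of triples $(x_b,z_b,y_b)$, $1\le b\le L$, such that
\begin{enumerate}[(i)]
\item $z_b\notin I$, $x_b=\inhib(z_b)$, and $y_b$ is a neighbor of $z_b$ with $\kappa(y_b)>\kappa(z_b)$;
\item $y_b\in\{x_{b+1},z_{b+1}\}$ for $b<L$;
\item if $k(y_b)=k(z_b)$, then $y_b\in I$ and $r(z_b)<r(y_b)$.
\end{enumerate}
Let $k_b=k(z_b)=\ell(x_b)$, and let $j_b$ be the level of $\{z_b,y_b\}$. The \emph{gap} and the \emph{load} of triple $b$ are
\[
g_b=j_b-k_b,\qquad
A_b=\big|\{w\in N[\{x_b,z_b,y_b\}]: k(w)\ge k_b,\ \ell(w)\le j_b\}\big|.
\]
We write $\Gamma=\sum_b g_b$ and $X=\sum_b\log A_b$.
\end{definition}

\paragraph{Connection to the Running Time}
The next lemma is deterministic. Its parameter $Q$ occurs only in the analysis.

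\begin{lemma}\label{lem:trace}
For every $Q\ge1$ and every list there is a chain with $\Gamma\le J+X/Q$ such that the list stops by time $O\big(Q\,(J+L+\Gamma+X)\big)$.
\end{lemma}
\begin{proof}
Consider any list $\Lambda(y,j)$. Put $g=j-k(y)$, and let $a(y,j,i)$ be the number of entries $z$ of the initial list with $k(z)\ge i$. Take $\theta$ from Lemma~\ref{lem:list}. If $|\mathcal A(\theta)|\le2^{Qg}$, or if all $z\in\mathcal A(\theta)$ have $k(z)\ge k(y)$, then
\begin{equation}\label{eq:trigger}
D(y,j)\le\tau(y,j)+4c\,\big(1+Qg+\log a(y,j,k(y))\big).
\end{equation}
Otherwise choose $z\in\mathcal A(\theta)$ with $k(z)$ minimum. Then $k(z)<k(y)$, so $z$ is a neighbor of $y$. Moreover $z\notin I$, since a neighbor in $I$ would force $\kappa(y)\le\kappa(z)$. Hence $\theta\le D(z,j)$, and
\begin{equation}\label{eq:block}
D(y,j)\le D(z,j)+4c\,\big(1+\log a(y,j,k(z))\big),\qquad a(y,j,k(z))>2^{Qg}.
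\end{equation}

Starting from the given list, we move from list to list. In case \eqref{eq:block} we move to $\Lambda(z,j)$ and call this a \emph{blocking jump}. In case \eqref{eq:trigger} we move to the list that defines $\tau(y,j)$, and we halt if there is none. If this move leads from the base list of a vertex $y\in I$ to a list of an earlier neighbor, we call it a \emph{dependency jump}.

A jump of either kind leads from some $\Lambda(y,j)$ to some $\Lambda(z,j)$, where $z\notin I$ and $\kappa(z)<\kappa(y)$. Before the next jump we visit at most the four lists
\[
\Lambda(z,j),\quad \Lambda(z,\ell(z)),\quad \Lambda(x,\ell(z)),\quad \Lambda(x,\ell(x)),\qquad\text{where } x=\inhib(z).
\]
So the process ends. Number the jumps $1,\dots,L$ in reverse order. Let jump $b$ lead from $\Lambda(y_b,j_b)$ to $\Lambda(z_b,j_b)$, and put $x_b=\inhib(z_b)$. This is a chain: conditions (i) and (ii) are clear, and (iii) holds because a blocking jump has $k(z_b)<k(y_b)$.

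We now add up the bounds. The at most four lists that follow jump $b$ belong to $z_b$ or $x_b$ and have level at most $j_b$. So each use of \eqref{eq:trigger} on one of them costs $O(1+Qg_b+\log A_b)$. This includes the term $c\,(j-\ell(y))\le c\,g_b$ in the trigger time. If jump $b$ is blocking, its use of \eqref{eq:block} costs $O(1+\log A_b)$. The at most four lists visited before any jump cost $O(QJ)$. This proves the time bound.

Finally, let $b\ge2$, so that $k(y_{b-1})=k_b$. If jump $b-1$ is a dependency jump, then $j_{b-1}=k_b$. If it is blocking, then \eqref{eq:block} gives $Q\,(j_{b-1}-k_b)<\log A_{b-1}$. In both cases
\[
g_b\le j_b-j_{b-1}+(\log A_{b-1})/Q .
\]
Summing, and using $g_1\le j_1$ and $j_L\le J$, gives $\Gamma\le J+X/Q$.
\end{proof}

\subsection{Proof Outline}

By Lemma~\ref{lem:trace}, it suffices to bound the length and the loads of a chain in terms of its gaps.

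\begin{theorem}\label{thm:chains}
There is a constant $C$ such that w.h.p.\ every chain satisfies $L+X\le C\,(J+\Gamma)$.
\end{theorem}

We prove this by a first-moment argument. We cut a chain into segments, one for each layer. The vertices of the segment in layer $k$ are all alive at the end of layer $k-1$. We use the randomness of layer $k-1$, and of no other layer, to limit the number of choices for this segment and the size of its neighborhood. The following lemma does this. It says that, for counting connected sets, the graph of vertices alive at $2s$ behaves like a graph of degree $O(1/s)$.

\begin{lemma}\label{lem:sets}
There is an absolute constant $C_0$ with the following property. Let $0<s\le1/4$, let $q\ge1$, let $R$ be a set of vertices, and let $y\in R$. Condition on the ranks of $R$ and on the history up to $s$, and call the vertices outside $R$ \emph{free}. Let $\mathcal S_t$ be the family of all sets $S$ of $q$ free vertices such that $S\cup\{y\}$ is connected and all its vertices are alive at $t$. Let $B_t(S)$ be the number of free vertices in $N[S\cup\{y\}]$ that are alive at $t$. Then
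\[
\E\Big[\sum_{S\in\mathcal S_{2s}}e^{sB_{2s}(S)/8}\Big]\le(C_0/s)^q .
\]
\end{lemma}

We prove Lemma~\ref{lem:sets} in Section~\ref{sec:sets}.

\subsection{Proofs of Theorems~\ref{thm:chains} and~\ref{thm:main}}

\begin{proof}[Proof of Theorem~\ref{thm:chains}]
We define weighted structures, show that their expected total weight is polynomial in $n$, and then derive structures of large weight from a chain.

\paragraph{Patterns}
A \emph{pattern} for layer $k\in\{1,\dots,J\}$ consists of
\begin{itemize}
\item integers $p\ge1$ and $0\le g\le J-k$;
\item a simple path $(x_1,z_1,\dots,x_p,z_p,y')$ in the graph, in which $z_b$ is not adjacent to $x_a$ for any $a<b$;
\item a set $W$ of \emph{leaves}, which are vertices off the path that are adjacent to it.
\end{itemize}
The vertex $y'$ is the \emph{exit}, and one of $x_1,z_1$ is designated as the \emph{entrance}. The pairs $(x_b,z_b)$ with $1<b<p$ are \emph{inner}, and the remaining path vertices are \emph{outer}. The pattern \emph{holds} if
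\begin{enumerate}[(a)]
\item all path vertices and leaves are alive at $t_{k-1}$;
\item all path vertices have rank at most $t_{k+g}$;
\item the inner vertices lie in layer $k$, and their ranks increase along the path.
\end{enumerate}
Its \emph{weight} is $0$ if it does not hold. Otherwise its weight is
\[
p^{p/2}\cdot2^{-5g}\cdot\prod_{w\in W}\frac{4^{k-\ell(w)}}{64}.
\]

\paragraph{Expected Weight in One Layer}
Fix $k$, a set $R$, and $y\in R$. Put $s=t_{k-2}$, and condition on the ranks of $R$ and on the history up to $s$. Consider the patterns for layer $k$ with entrance $y$ in which all other vertices, including the leaves, are free. We claim that their expected total weight is at most an absolute constant $C_1$.

Fix $p$ and $g$, and put $q=2p$ and $p'=\max\{p-2,0\}$. Condition further on the history up to $2s=t_{k-1}$. The free vertices that are alive now have independent ranks, uniform in $(2s,1)$, with density at most $2$. By (a), the path has vertex set $S\cup\{y\}$ for some $S\in\mathcal S_{2s}$. Fix $S$.

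There are at most $(2p+1)^5$ ways to choose the outer vertices. There are then at most $(2p')!/p'!$ ways to choose the sequence of inner vertices $x_b$. This determines the path, because an inner $z_b$ must be the unique remaining vertex whose first neighbor among $x_1,\dots,x_p$ is $x_b$.

For a fixed path, (c) has probability at most $(4s)^{2p'}/(2p')!$. There are $2p-2p'\le4$ outer vertices other than $y$, and each satisfies (b) with probability at most $t_{k+g}=4s\cdot2^g$. So the expected number of paths on $S\cup\{y\}$ that satisfy (b) and (c) is at most
\[
(2p+1)^5\,(4s)^{2p}\,2^{4g}/p'! .
\]

There are at most $B_{2s}(S)$ possible leaves, and their ranks are independent of each other and of the ranks of the path. A possible leaf $w$ lies in layer $k+a$ with probability at most $4s\cdot2^a$, so $\E[4^{k-\ell(w)}]\le8s$. Summing over all sets $W$ therefore contributes a factor of at most
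\[
(1+s/8)^{B_{2s}(S)}\le e^{sB_{2s}(S)/8}.
\]
Now sum over $S$ and apply Lemma~\ref{lem:sets}. The expected total weight is at most
\[
C_1:=\sum_{p\ge1}\sum_{g\ge0}\frac{p^{p/2}\,(2p+1)^5\,(4C_0)^{2p}}{p'!}\;2^{-g}<\infty .
\]

\paragraph{Expected Weight over All Layers}
A \emph{certificate} is a nonempty sequence of patterns for strictly increasing layers, subject to three conditions. The entrance of the first pattern is its vertex $x_1$. The entrance of every later pattern is the exit of the pattern before it. Apart from these identifications, all vertices, including the leaves, are distinct. The weight of a certificate is the product of the weights of its patterns.

Fix a certificate whose last layer is less than $k$, and let $R$ be the set of all its vertices. Its weight is determined by the ranks of $R$ and the history up to $t_{k-2}$. By the claim, its extensions by one pattern for layer $k$ have expected total weight at most $C_1$ times its own expected weight. For the first pattern, we apply the claim with $R=\{y\}$ for each of the at most $n$ entrances $y$.

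Thus, for a fixed set of $i$ layers, the certificates have expected total weight at most $nC_1^i$. Summing over all sets of layers gives at most $n(1+C_1)^J$. By Markov's inequality, w.h.p.\
\begin{equation}\label{eq:markov}
\text{the total weight of all certificates is at most } 2^{O(J)}.
\end{equation}

\paragraph{From Chains to Certificates}
Assume \eqref{eq:markov}, and fix a nonempty chain. The values $\kappa(z_b)=\kappa(x_b)$ strictly increase with $b$, and $\kappa(y_L)$ is larger still. So the chain has $2L+1$ distinct vertices, and the triples with $k_b=k$ are consecutive. We call them \emph{segment $k$}. Let $L_k$ be their number and $S_k$ the set of their vertices. Below, $k$ ranges over the nonempty segments.

Suppose that triple $b$ is not the last of its segment. Then (ii) and (iii) give $y_b=x_{b+1}$ and $r(x_b)<r(z_b)<r(x_{b+1})$, and hence $g_b=0$. Also, no $z_b$ is adjacent to an $x_a$ with $a<b$, because $x_b$ is the inhibitor of $z_b$. Therefore segment $k$ is the path of a pattern for layer $k$ that holds, with $p=L_k$ and with $g$ equal to the gap of its last triple. By (ii), these patterns form a certificate without leaves.

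We now add leaves. Let $W_k$ be the set of vertices $w\in N[S_k]$ with $k(w)\ge k$, and put
\[
Y_k=\sum_{w\in W_k}4^{k-\ell(w)},\qquad c_w=\sum_{k:\,w\in W_k}4^{k-\ell(w)} .
\]
Since $w\in W_k$ implies $\ell(w)\ge k$, we have $c_w\le4/3$. Each vertex $w$ off the chain may be made a leaf of one segment $k$ with $w\in W_k$, or of none. All such choices give distinct certificates whose patterns hold. Their total weight is
\[
2^{-5\Gamma}\prod_kL_k^{L_k/2}\prod_{w\text{ off the chain}}\Big(1+\frac{c_w}{64}\Big).
\]
As $1+u\ge2^u$ for $u\in[0,1]$, the bound \eqref{eq:markov} yields
\[
\sum_kL_k\log L_k+\sum_{w\text{ off the chain}}c_w=O(J+\Gamma).
\]
Since $L_k\le1+L_k\log L_k$, this gives $L=O(J+\Gamma)$. The vertices on the chain contribute at most $\frac43(2L+1)$ to $\sum_wc_w=\sum_kY_k$. So $\sum_kY_k=O(J+\Gamma)$ as well.

Every vertex counted by $A_b$ lies in $W_{k_b}$ and contributes at least $4^{-g_b}$ to $Y_{k_b}$. Hence $A_b\le4^{g_b}Y_{k_b}$. Using $\log(Y_k/L_k)\le Y_k/L_k$, we conclude that
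\[
X\le2\Gamma+\sum_kL_k\log Y_k\le2\Gamma+\sum_k\big(L_k\log L_k+Y_k\big)=O(J+\Gamma).\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Assume the conclusion of Theorem~\ref{thm:chains}, with $C\ge1$. Apply Lemma~\ref{lem:trace} with $Q=2C$ to any list. The resulting chain satisfies
\[
L+X\le C\,(J+\Gamma)\le2CJ+X/2 .
\]
So $L$, $X$, and $\Gamma$ are all $O(J)$, and the list stops by time $O(J)=O(\log n)$.
\end{proof}

\subsection{Proof of Lemma~\ref{lem:sets}: Counting Connected Sets}\label{sec:sets}

\begin{proof}
We combine two estimates. There are few sets with a small neighborhood, and a set with a large neighborhood is unlikely to stay alive. Note that $\mathcal S_t$ and $B_t(S)$ can only shrink as $t$ grows, and that both are determined by the history up to $t$.

\paragraph{Few Sets Have Small Neighborhoods}
For every outcome, every $t$, and every $b\ge0$,
\begin{equation}\label{eq:count}
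|\{S\in\mathcal S_t:B_t(S)\le b\}|\le\binom{\lfloor b\rfloor}{q}\le(eb/q)^q .
\end{equation}
This is the usual exploration argument from percolation theory; see \cite{Kes82}. Start with $\{y\}$. Among the unexamined free vertices that are alive at $t$ and adjacent to the current set, examine the one of smallest index. Record whether it lies in $S$, and add it to the current set if it does. Repeat for as long as possible. The record has at most $B_t(S)$ bits, exactly $q$ of which are ones. Padded with zeros to length $\lfloor b\rfloor$, it determines $S$.

\paragraph{Large Neighborhoods Do Not Last}
Let $s\le u<u'\le2s$, and fix $S$. Then
\begin{equation}\label{eq:survive}
\Pr\big[S\in\mathcal S_{u'}\text{ and }B_{u'}(S)\ge b\ \big|\ \text{history up to }u\big]\le e^{-b(u'-u)} .
\end{equation}
To see this, reveal the history continuously in $t$. Each free vertex whose rank has not yet appeared receives its rank at rate $1/(1-t)\ge1$. If this happens to one of the $B_t(S)$ free alive vertices in $N[S\cup\{y\}]$, that vertex joins $I$, and $S$ leaves $\mathcal S_t$. So $\mathbf 1[S\in\mathcal S_t]\exp\big(\int_u^tB_v(S)\,dv\big)$ is a supermartingale. On the event in \eqref{eq:survive}, its value at $u'$ is at least $e^{b(u'-u)}$. Markov's inequality gives \eqref{eq:survive}.

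\paragraph{Choosing the Interval}
We apply \eqref{eq:count} at the start of an interval and \eqref{eq:survive} across it. This needs an interval on which $B_t(S)$ does not drop too much. Let $u_i=s+2^{-i}s$ for $i\ge0$, so that $u_0=2s$ and $u_i-u_{i+1}=2^{-i-1}s$. For $S\in\mathcal S_{2s}$, let $i$ be an index that maximizes $4^{-i}B_{u_i}(S)$, and let
\[
h=\big\lfloor(s/q)\,4^{-i}B_{u_i}(S)\big\rfloor .
\]
We call $(i,h)$ the \emph{type} of $S$. By the choice of $i$,
\[
B_{2s}(S)<(h+1)\frac qs,\qquad
B_{u_{i+1}}(S)<4^{i+1}(h+1)\frac qs,\qquad
B_{u_i}(S)\ge4^ih\,\frac qs .
\]

\paragraph{Wrap-Up}
By \eqref{eq:count} at $t=2s$, there are at most $(e/s)^q$ sets with $h=0$. Together they contribute at most $(e^{9/8}/s)^q$ to the sum in the lemma.

Now fix $i\ge0$ and $h\ge1$. By \eqref{eq:count}, the history up to $u_{i+1}$ leaves at most $(e\,4^{i+1}(h+1)/s)^q$ candidates for this type. By \eqref{eq:survive}, each candidate ends up in $\mathcal S_{2s}$ with this type with probability at most $\exp(-2^{i-1}hq)$. It then contributes at most $\exp((h+1)q/8)\le\exp(2^{i-2}hq)$. So the expected contribution of the type is at most $(\alpha_{i,h}/s)^q$, where
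\[
\alpha_{i,h}=e\,4^{i+1}(h+1)\exp(-2^{i-2}h).
\]
The lemma follows with $C_0=e^{9/8}+\sum_{i\ge0,\,h\ge1}\alpha_{i,h}<\infty$.
\end{proof}

\section{Corollaries}\label{sec:cor}

\subsection{Linear Work}

If any MIS will do, the number of processors can be reduced by a factor $\log n$. Here we assume that the graph is given by adjacency arrays with cross pointers between the two copies of each edge, since sorting the edges would exceed the work bound.

\begin{corollary}
An EREW PRAM with $\lceil(n+m)/\log n\rceil$ processors can compute an MIS in $O(\log n)$ time w.h.p.
\end{corollary}
\begin{proof}
Let $M=n+m$ and $P=\lceil M/\log n\rceil$. The \emph{size} of a graph is its number of vertices plus its number of edges. With $P$ processors, prefix sums over the whole input take $O(\log n)$ time, and so does Theorem~\ref{thm:main} on a graph of size $O(P)$.

\paragraph{Reducing the Degree}
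Mark the vertices of rank at most $1/\log n$. W.h.p.\ they induce a graph of size $O(P)$. Indeed, Chernoff bounds show that $O(n/\log n)$ vertices are marked, that each vertex of degree $d\ge\log^2n$ has $O(d/\log n)$ marked neighbors, and that the marked vertices of smaller degree have total degree $O(P)$. Compute the greedy MIS of this graph by Theorem~\ref{thm:main}, and delete it together with its neighbors. By the argument for \eqref{eq:survive}, a vertex remains and has at least $b$ remaining neighbors with probability at most $e^{-b/\log n}$. So w.h.p.\ the remaining graph has maximum degree $O(\log^2n)$; this is the degree bound of \cite{BFS12}.

\paragraph{Reducing the Size}
Run $\lceil\log\log n\rceil$ rounds of Luby's algorithm. In each round, the vertices draw fresh random priorities, and the local minima join the MIS and are deleted with their neighbors. A round removes all isolated vertices and, in expectation, at least half of the edges \cite{MRSZ11}. One priority affects only $O(\log^6n)$ edges. So by McDiarmid's inequality, w.h.p.\ the number of remaining edges exceeds its expectation by at most $n^{2/3}$ in every round. The size before round $i$ is therefore $M_i=O(2^{-i}M+n^{2/3})$. After the last round it is $O(P)$, and we finish with Theorem~\ref{thm:main}.

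\paragraph{Balancing the Load}
It remains to run these rounds in $O(\log n)$ time. Beforehand, arrange the vertices in a table with $\lceil\log^4n\rceil$ rows and $w=\lceil n/\lceil\log^4n\rceil\rceil$ columns, and rotate each row by an independent uniform shift. Each column stores its vertices and their adjacency entries in an array of polylogarithmic length, and it receives $\lfloor P/w\rfloor=\Omega(\log^3n)$ processors. This setup takes $O(\log n)$ time.

A round then consists of $O(1)$ exchanges through mailboxes at fixed addresses and $O(1)$ prefix sums within each column, one of which compacts the column. The shifts are independent of the priorities. Given the priorities, the length of a column before round $i$ is a sum of independent terms of size $O(\log^2n)$, with mean $O(M_i/w)$. So w.h.p.\ it is $O(M_i/w+\log^3n)$. We may therefore allot $O(2^{-i}\log n+\log\log n)$ steps to round $i$. These allotments sum to $O(\log n)$.
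\end{proof}

\subsection{Maximal Matching and $(\Delta+1)$-Vertex-Coloring}

\begin{corollary}
On an EREW PRAM, w.h.p.\ $O(\log n)$ time suffices to compute a maximal matching with $O(n+m\Delta)$ processors, and a $(\Delta+1)$-vertex-coloring with $O(n(\Delta+1)^2)$ processors.
\end{corollary}
\begin{proof}
Apply Theorem~\ref{thm:main} to the line graph and to the Cartesian product with $K_{\Delta+1}$, respectively. The maximal independent sets of these graphs are the required objects \cite{Lub86}. Both graphs can be built in $O(\log n)$ time with the stated numbers of processors.
\end{proof}

\subsection{Correlation Clustering}

Here every pair of vertices is labeled similar or dissimilar, and we seek a partition that contradicts as few labels as possible. Take the randomized greedy MIS of the graph of similar pairs, and put every other vertex into the cluster of its inhibitor. Ailon, Charikar, and Newman \cite{ACN08} showed that the expected cost is at most three times the optimum. Given the MIS, the inhibitors are found by sorting and prefix sums.

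\begin{corollary}
Given the $m$ similar pairs, an EREW PRAM with $O(n+m)$ processors can compute an expected $3$-approximation for correlation clustering in $O(\log n)$ time w.h.p.
\end{corollary}

\appendix
\section{Lower Bound}\label{app:lower}

We use the following theorem of Cook, Dwork, and Reischuk \cite{CDR86}. Suppose that a Boolean function has an input at which each of $a$ single-bit changes alters its value. Then every deterministic CREW PRAM for this function takes $\Omega(\log a)$ steps, however many processors it has.

\begin{lemma}
Suppose that a randomized CREW PRAM, given any $n$-vertex graph as an array of edges, outputs an MIS within $T$ steps with probability at least $3/4$. Then $T=\Omega(\log n)$.
\end{lemma}
\begin{proof}
Let $q=\lfloor\sqrt n\rfloor$. Take $q$ \emph{main} vertices, and two private vertices for each pair of main vertices. Pad the graph to $n$ vertices with isolated ones. Each pair of main vertices has one input bit and one slot in the edge array. The slot holds the edge between the two main vertices if the bit is $1$, and the edge between their private vertices otherwise. The array can be built from the bits in $O(1)$ steps.

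By Markov's inequality, we can fix the random choices so that the machine succeeds on the all-zero input and on at least half of the inputs with a single $1$. On the all-zero input, all main vertices are isolated and are reported as \IN. On each of the other successful inputs, some main vertex is not reported as \IN. So one main vertex changes its output under at least $(q-1)/4$ single-bit changes. Apply the theorem to the function that tells whether this vertex is reported as \IN{} after $T$ steps.
\end{proof}

\end{document}
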